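\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\TV}{\mathsf{TV}}
\newcommand{\Var}{\mathsf{Var}}
\newcommand{\SC}{\mathsf{SC}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\ER}{Erd\H{o}s--R\'enyi}

\title{From Fourier Coefficients to Total Variation\\ in Latent Space Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

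\begin{document}
\maketitle

\begin{abstract}
In a latent space model, $n$ vertices receive independent hidden labels, and each pair (or $r$-tuple) of vertices produces an observation whose law depends on its labels. Small low-degree Fourier coefficients are usually read as evidence that such a model is computationally hard to tell from noise. We study when they imply that no test at all can do so.

Our main contribution is a lifting theorem for arbitrary latent spaces, kernels, alphabets and arities. Its one hypothesis concerns a single vertex: in a somewhat larger sample, a genuine vertex should be hard to tell from an impostor whose observations are pure noise. Under this hypothesis, the total variation distance to the null is controlled by the Fourier coefficients of small connected subgraphs. The proof runs one exploration process forwards in the larger sample and backwards in the smaller one, and never estimates a high-degree coefficient.

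We use the theorem to show that: 1) For every graphon satisfying the hypothesis, testing against \ER{} has no statistical-computational gap. A single signed subgraph count succeeds whenever any test does, and bounded-degree polynomials come arbitrarily close to the optimal advantage; 2) Every regular graphon of density $p\in[1/n,1/2]$ with $d$-dimensional concentration of measure is indistinguishable from \ER{} once $d\ge (np)^3\,\mathsf{polylog}(n)$. This includes every measurable kernel on the sphere.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents
\newpage

\section{Introduction}

Random geometric graphs, stochastic block models, spiked matrices and planted constraint satisfaction problems are all generated by attaching independent hidden labels to vertices. The first question about any of them is whether the labels leave a detectable trace. Two answers are usually sought, by different methods: one computes Fourier coefficients to find where low-degree polynomials fail, and one analyses the full likelihood ratio to find where all tests fail. We work in the following generality.

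\begin{definition}[Latent Space Model]\label{def:model}
A model of arity $r\ge2$ consists of probability spaces $(\mathcal X,\mu)$ and $(\mathcal Y,\pi)$ and a measurable function $\ell(y;x_1,\dots,x_r)\ge0$, symmetric in $x_1,\dots,x_r$, with $\int\ell(y;x)\pi(dy)=1$ for all $x$. Under the planted law $P_n$, one draws $x_1,\dots,x_n$ independently from $\mu$ and then observes $Y_e\sim\ell(y;x_e)\pi(dy)$, independently for each $r$-set $e\subseteq[n]$. Under the null law $Q_n$, the $Y_e$ are independent with law $\pi$.

A \emph{graphon model} is the case $r=2$, $\pi=\mathsf{Bern}(p)$ and $Y_{ij}\sim\mathsf{Bern}(W(x_i,x_j))$, where $W:\mathcal X^2\to[0,1]$ is symmetric and $0<p\le1/2$. Then $Q_n=\mathsf G(n,p)$.
\end{definition}

All ingredients may depend on $n$. For a set $H$ of $r$-sets, viewed as a hypergraph without isolated vertices, define
\begin{equation}\label{eq:fourier}
L^H:=\E_x\prod_{e\in H}\big(\ell(Y_e;x_e)-1\big),\qquad
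\beta(H):=\E_Q\big[(L^H)^2\big],\qquad
B_v(n):=\sum_{\substack{H\subseteq\binom{[n]}{r}\text{ connected}\\ |V(H)|=v}}\beta(H).
\end{equation}
In a graphon model, $L^H=\Phi(H)\chi_H$ and $\beta(H)=\Phi(H)^2$, where $\chi_H=\prod_{e\in H}(Y_e-p)/\sqrt{p(1-p)}$ and $\Phi(H)=\E_P\chi_H$ is the $p$-biased Fourier coefficient. The low-degree framework \cite{Hop18} predicts that testing is computationally hard when the sum of $\beta(H)$ over small nonempty $H$ tends to zero. The goal of this paper is a general condition under which the same quantities determine the total variation distance. Two lines of work lead to this goal.

\paragraph{1. Testing for geometry.}
In the spherical random geometric graph, $\mu$ is uniform on $\mathbb S^{d-1}$ and $W(x,y)=\ind[\langle x,y\rangle\ge\tau]$ has mean $p$. Signed triangles detect the geometry when $d\ll(np\log(1/p))^3$, and they were conjectured to be optimal \cite{BDER16,LMSY22}. This was proved for constant $p$ in \cite{BDER16}. Following \cite{BBN20}, Liu, Mohanty, Schramm and Yang \cite{LMSY22} proved indistinguishability for $d\ge n^3p^2\mathsf{polylog}(n)$, and for $d\gg\log^{36}n$ at constant average degree. Bangachev and Bresler \cite{BB24} bounded the Fourier coefficients of this model and established the conjectured exponent for low-degree tests when $np\ge n^{\Omega(1)}$. They asked whether information-theoretic convergence can be derived from squared Fourier coefficients. That question is our starting point.

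The conjecture has since been proved by other methods in growing ranges of $p$ \cite{HMS26,DMSWX26a}, most recently for $np\ge n^{\Omega(1)}$ by Du, Mao, Sun, Wu and Xu \cite{DMSWX26b}. Thresholds are also known for several classes of dense kernels on the sphere \cite{MWX26,HL26}. Each of these proofs is tailored to its model. Yet each concludes that a small signed subgraph count is optimal, which calls for a common explanation.

\paragraph{2. Statistical-computational gaps.}
Small subgraph counts are not always optimal, as planted clique shows. Several results identify settings in which low-degree information suffices. Mossel, Sly and Sohn \cite{MSS24} proved that cycle counts are optimal below the weak recovery threshold in sparse block models and planted factor graphs with a fixed finite label set. Low-degree bounds imply total variation bounds after adding noise for permutation-invariant distributions on $\{\pm1\}^n$ \cite{HKKLMT26}; see \cite{CL26} for planted subgraphs under noise and a treewidth condition. We know of no earlier result of this kind for unrestricted latent spaces and kernels.

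\subsection{Organization of Paper}
Sections~\ref{sec:challenges} and~\ref{sec:ideas} explain the obstacles and our approach, and Section~\ref{sec:results} states the results. The main theorem is proved from first principles in Section~\ref{sec:main}. Section~\ref{sec:prelim} lists the standard facts used in the applications, which occupy Sections~\ref{sec:counts}--\ref{sec:sphere}.

\subsection{Challenges in Passing from Low Degree to Total Variation}\label{sec:challenges}

\paragraph{Approach 0: Summing All Coefficients.}
We have $\chi^2(P_n\|Q_n)=\sum_{H\ne\emptyset}\beta(H)$. There are $2^{\Theta(v^2)}$ graphs on $v$ vertices, so estimates that decay exponentially in $v$ cannot be summed, as noted in \cite{BB24}. Moreover, rare label configurations can make this sum huge even when $\TV(P_n,Q_n)\to0$.

\paragraph{Approach 1: Revealing the Other Labels.}
One can add vertices one at a time and bound the information in each new vertex with all earlier labels revealed \cite{LMSY22}. This is a tractable problem with a single hidden label. However, it needs each vertex to contribute $o(1/n)$, and the revealed labels often raise the contribution far above that level.

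\paragraph{Approach 2: Analysing the Posterior.}
The sharp results of \cite{MWX26,DMSWX26a,DMSWX26b} keep the labels hidden and bound posterior moments. The closest to our work is \cite{DMSWX26b}, which derives a cavity recurrence for these moments by deleting one vertex at a time. There, the recurrence is closed using the algebra and hypercontractivity of spherical harmonics. A general latent space offers no such structure.

\subsection{Main Ideas}\label{sec:ideas}
Let $L_V$ be the likelihood ratio of the observations inside a vertex set $V$. For this sketch, suppose that in a sample of size $N\gg n$, deleting a vertex always changes the likelihood ratio by a factor of at most $\kappa$. The total $L_{[N]}$ may still be exponentially large.

\paragraph{Motivation: Subsampling as Noise.}
The law $P_n$ is obtained from $P_N$ by keeping $n$ random vertices. A Fourier term on $v$ vertices survives with probability at most $(n/N)^v$. Noise is a familiar way to suppress high degrees (see, e.g., \cite{BBHLS21}), but it requires a norm bound before the noise is applied, and $\|L_{[N]}\|_2$ is much too large.

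\paragraph{1. Strategy: Exploring One Component.}
We group the terms of $L_{[N]}=\sum_HL^H$ by exploring the component of vertex $1$ in $H$, and we stop when more than $D$ vertices have been found. If the exploration finishes earlier, independence of the labels splits off a small connected term. This is the polymer structure behind cluster expansions (compare \cite{WM25}). It remains to bound the unfinished explorations.

\paragraph{2. Key Idea: A Norm That Follows the Exploration.}
Once a set $A$ has been explored, we measure a function $F$ by its \emph{energy} $\E_Q[F^2/L_{[N]\setminus A}]$. At the start, $F=L_{[N]}$ has energy exactly $1$. Each step is an orthogonal decomposition and changes the weight by a factor of at most $\kappa$. Hence all unfinished explorations together have energy at most $\kappa^D$.

\paragraph{3. Construction: Forwards at Size $N$, Backwards at Size $n$.}
Subsampling multiplies this energy by at most $(n/N)^D$. We then reassemble the surviving terms in the smaller sample, paying another factor $\kappa^D$. Components with more than $D$ vertices therefore contribute at most $(\kappa^2n/N)^D$ to the information in one vertex.

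\paragraph{4. Analysis: Rare Failures.}
In applications, the bound $\kappa$ fails with a small probability. We truncate at each node of the exploration, using events that depend only on unexplored vertices. Such truncations preserve all orthogonality relations exactly.

\medskip
The hypothesis can be checked by Approach 1, which now only has to show that a vertex contributes $O(1)$ rather than $o(1/n)$.

\subsection{Results}\label{sec:results}

\subsubsection{Main Result: Lifting Low-Degree Bounds to Total Variation}

Let $P_N'$ be the law in which the observations inside $[N-1]$ follow $P_{N-1}$, while those involving vertex $N$ are independent samples from $\pi$. Thus vertex $N$ is an impostor.

\begin{definition}[Inconspicuous Vertices]\label{def:incon}
Let $K\ge1$ and $\varepsilon\in[0,1]$. A model is \emph{$(K,\varepsilon)$-inconspicuous at size $N$} if, for every event $\mathcal A$,
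\[
P_N(\mathcal A)\le K P_N'(\mathcal A)+\varepsilon\qquad\text{and}\qquad P_N'(\mathcal A)\le K P_N(\mathcal A)+\varepsilon .
\]
\end{definition}

This is the notion of closeness used in differential privacy \cite{DKMMN06}. It allows $P_N$ and $Q_N$ to be nearly singular.

\begin{theorem}\label{thm:main}
Suppose that a latent space model is $(K,\varepsilon)$-inconspicuous at size $N$. Let $2\le n\le N$ and $D\ge2$ be integers, and put
\[
\kappa=2K,\qquad b=\sum_{v=2}^D\kappa^vB_v(n)+n\Big(\frac{\kappa^2n}{N}\Big)^D,\qquad \eta=(16N)^{D+1}\sqrt\varepsilon,\qquad s=4b+\eta .
\]
If $b\le n$, then for all $t>0$,
\[
\TV(P_n,Q_n)\le\eta+1-\ee^{-s-\sqrt s}\qquad\text{and}\qquad P_n\Big(\log\frac{dP_n}{dQ_n}>t\Big)\le\eta+\frac{s+\sqrt s}{t}.
\]
\end{theorem}

Since $\kappa^vB_v(n)\le B_v(\lceil\kappa n\rceil)$, a low-degree lower bound can be used as a black box.

\begin{corollary}\label{cor:lift}
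Consider a sequence of models that are $(K,\varepsilon)$-inconspicuous at size $N$, where either
\begin{enumerate}
\item $N=\lceil n^{1+\gamma}\rceil$, $K\le n^{\gamma/3}$, $\varepsilon=n^{-\omega(1)}$ and $D=\lceil4/\gamma\rceil$, for a constant $\gamma\in(0,1]$; or
\item $K$ is constant, $N=\lceil12K^2n\rceil$, $\varepsilon\le\exp(-3\log^2n)$ and $D=\lceil\log n\rceil$.
\end{enumerate}
If $\sum_{v\le D}B_v(\lceil2Kn\rceil)\to0$, then $\TV(P_n,Q_n)\to0$.
\end{corollary}

\begin{remark}[Some Hypothesis Is Needed]
Plant a clique in $\mathsf G(n,1/2)$ by including each vertex with probability $n^{-2/3}$. Then $B_v(n)\to0$ for every fixed $v$, but $\TV(P_n,Q_n)\to1$. Here Definition~\ref{def:incon} fails, because an impostor is almost never adjacent to the whole clique.
\end{remark}

\subsubsection{Application I: Optimality of Signed Subgraph Counts}

For graphons, the same exploration also bounds variances under the planted law. This gives a matching converse with an efficient test. The \emph{signed count} of a graph $H$ is $\SC_H=\sum_{H'}\chi_{H'}$, summed over the copies $H'$ of $H$ in the complete graph on $[n]$.

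\begin{theorem}\label{thm:nogap}
Fix $K\ge1$ and $\gamma\in(0,1]$. Consider any sequence of graphon models with $p\ge n^{-O(1)}$ that are $(K,n^{-\omega(1)})$-inconspicuous at size $\lceil n^{1+\gamma}\rceil$. Let $D=\lfloor1/\gamma\rfloor+1$ and $B=\sum_{v\le D}B_v(n)$.
\begin{enumerate}
\item $\TV(P_n,Q_n)\to0$ if and only if $B\to0$.
\item $\TV(P_n,Q_n)\to1$ if and only if $B\to\infty$. In that case, thresholding $\SC_{H_n}$ succeeds with high probability, for some connected graphs $H_n$ on at most $D$ vertices.
\item For every $\xi>0$, there are polynomials $g_n$ of degree $O_{K,\gamma,\xi}(1)$ such that, for large $n$,
\[
P_n(g_n>0)-Q_n(g_n>0)\ge\TV(P_n,Q_n)-\xi .
\]
\end{enumerate}
\end{theorem}

Read in the contrapositive, this is a statement about all graphons with $p\ge n^{-O(1)}$. If bounded-degree polynomial tests fall short of the likelihood ratio test, then for all fixed $K$ and $\gamma$, a single vertex in a sample of size $n^{1+\gamma}$ changes the likelihood by a factor exceeding $K$ with non-negligible probability, under $P_N$ or $P_N'$.

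\subsubsection{Application II: A Universal Bound for Detecting Geometry}

We verify the hypothesis from a concentration property: even a very small subset of the latent space is seen with the correct density by almost every point.

\begin{definition}[Concentrated Graphons]\label{def:conc}
A graphon model is \emph{$d$-concentrated} if, for all $h\ge t\ge1$ with $ht\le d$ and all probability measures $\nu\le\ee^h\mu$,
\[
\mu\Big\{x:\Big|\frac1p\int W(x,z)\,\nu(dz)-1\Big|>\sqrt{ht/d}\Big\}\le\ee^{-t}.
\]
It is \emph{regular} if $\int W(x,z)\mu(dz)=p$ for almost every $x$.
\end{definition}

\begin{proposition}\label{prop:incon}
If $1\le t\le Np$ and $d\ge400(Npt)^2\log(\ee/p)$, then every $d$-concentrated graphon model is $(2,\min\{1,6N^2\ee^{-t}\})$-inconspicuous at size $N$.
\end{proposition}

In particular, Theorem~\ref{thm:nogap} applies to every $d$-concentrated model with $p\ge1/n$ and $d\ge(np)^2n^{\Omega(1)}$. For regular models, we can also bound the remaining low-degree terms.

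\begin{theorem}\label{thm:universal}
Let $1/n\le p\le1/2$ and $d\ge(np)^3\log^{22}n$. Every sequence of regular $d$-concentrated graphon models satisfies $\TV(P_n,\mathsf G(n,p))\to0$.
\end{theorem}

\begin{proposition}\label{prop:sphere}
Let $\mu$ be uniform on $\mathbb S^{d-1}$ and let $W(x,y)=k(\langle x,y\rangle)$ have mean $p$, where $k:[-1,1]\to[0,1]$ is any measurable function. This model is regular and $d/(10^6\log^2(\ee/p))$-concentrated.
\end{proposition}

\begin{corollary}\label{cor:sphere}
For any sequence of measurable kernels on $\mathbb S^{d-1}$ with means $p\in[1/n,1/2]$, the condition $d\ge(np)^3\log^{25}n$ implies $\TV(P_n,\mathsf G(n,p))\to0$.
\end{corollary}

The threshold kernel shows that both bounds are tight up to the power of the logarithm \cite{BDER16,LMSY22}. For that kernel and $np\ge n^{\Omega(1)}$, the results of \cite{BDER16,DMSWX26b} are sharper than Corollary~\ref{cor:sphere}, since they give the exact logarithmic factor. The corollary adds arbitrary kernels and all average degrees between constant and $n^{o(1)}$.

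\begin{remark}
Take any spherical kernel of constant density and $d\ge n^{8/3+c}$. Then Theorem~\ref{thm:nogap} applies with some $\gamma\in(1/3,1/2)$, so $D=3$. Edges and two-edge paths have zero coefficient. Hence signed triangles succeed whenever any test does, and no Fourier coefficient had to be estimated to see this.
\end{remark}

\section{Proving the Lifting Theorem}\label{sec:main}

\subsection{The Main Argument in Theorem~\ref{thm:main}}\label{sec:argument}

In this section, $\E$ and all norms refer to the null law. Write $Y_V=(Y_e)_{e\subseteq V}$ and
\[
L_V=\E_x\prod_{e\in\binom Vr}\ell(Y_e;x_e)=\sum_{H\subseteq\binom Vr}L^H,\qquad\text{so that}\qquad \E[L_V\mid Y_U]=L_{U\cap V}.
\]
The function $L^H$ depends only on $(Y_e)_{e\in H}$, and averaging over any one of these variables gives zero. It is multiplicative over the connected components of $H$.

We use the hypothesis only in the following form: for all $i\in V\subseteq[N]$,
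\begin{equation}\label{eq:hyp}
\E\big[L_V\ind\{L_V>\kappa L_{V\setminus i}\}\big]\le2\varepsilon,\qquad
\E\big[L_{V\setminus i}\ind\{L_{V\setminus i}>\kappa L_V\}\big]\le2\varepsilon.
\end{equation}
To see this, assume by symmetry that $i=N$. The event $\mathcal A=\{L_V>\kappa L_{V\setminus i}\}$ depends only on $Y_V$, so $P_N'(\mathcal A)\le P_N(\mathcal A)/\kappa$. Definition~\ref{def:incon} gives $P_N(\mathcal A)\le P_N(\mathcal A)/2+\varepsilon$, which is the first bound. The second is symmetric.

\paragraph{Step 1: The Exploration Tree.}
Given $H\subseteq\binom{[N]}r$, we maintain a set $\Gamma$ of discovered vertices and a subset $A$ of explored vertices. Initially $\Gamma=\{1\}$ and $A=\emptyset$. As long as $A\neq\Gamma$ and $|\Gamma|\le D$, we take $i=\min(\Gamma\setminus A)$, let $T$ be the set of vertices outside $\Gamma$ that share an edge of $H$ with $i$, and replace $(A,\Gamma)$ by $(A\cup\{i\},\Gamma\cup T)$.

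All sequences $\sigma=(T_1,\dots,T_j)$ allowed by these rules, with each $T$ an arbitrary subset of the undiscovered vertices, form a rooted tree. Each $H$ follows one path from the root to a leaf. We write $A_\sigma,\Gamma_\sigma,i_\sigma$ for the data at $\sigma$. The depth of $\sigma$ is $|A_\sigma|\le D$. A node is \emph{small} if $|\Gamma_\sigma|\le D$. Small leaves have $A_\sigma=\Gamma_\sigma$ and are called \emph{closed}; the other leaves are called \emph{open}. All internal nodes are small.

A small node is described by a word with at most $D-1$ vertices and at most $D$ separators. So the number $M$ of small nodes satisfies
\begin{equation}\label{eq:M}
M\le4^DN^{D-1}.
\end{equation}

Let $\Psi_\sigma$ be the sum of $L^H$ over all $H$ whose path visits $\sigma$. Then $L_{[N]}$ is the sum of $\Psi_\tau$ over the leaves $\tau$. Whether $H$ reaches a closed leaf $\tau$ depends only on the component of vertex $1$, and this component then has vertex set $\Gamma_\tau$. Therefore
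\begin{equation}\label{eq:closed}
\Psi_\tau=w_\tau\,L_{[N]\setminus\Gamma_\tau},\qquad w_\tau=\sum_{H}L^H,\qquad\E w_\tau^2=\sum_H\beta(H),
\end{equation}
where the sums run over connected $H$ on $\Gamma_\tau$ that reach $\tau$. The \emph{trivial} leaf has $\Gamma_\tau=\{1\}$ and $w_\tau=1$.

\paragraph{Step 2: The Exploration as a Sequence of Projections.}
For an internal node $\sigma$, let
\[
\cR_\sigma=\Big\{e\in\tbinom{[N]}r:\ i_\sigma\in e,\ \ e\cap A_\sigma=\emptyset,\ \ e\not\subseteq\Gamma_\sigma\Big\}.
\]
For $T\subseteq[N]\setminus\Gamma_\sigma$, let $E_T$ be the operator that averages over all $Y_e$ with $e\in\cR_\sigma$ and $e\not\subseteq\Gamma_\sigma\cup T$. For the child $\tau=(\sigma,T)$, put
\[
\Pi_\tau=\sum_{T'\subseteq T}(-1)^{|T\setminus T'|}E_{T'} .
\]
Since $E_TE_{T'}=E_{T\cap T'}$, the operators $\Pi_\tau$ for the children of $\sigma$ are mutually orthogonal projections that sum to the identity, and $E_U\Pi_\tau=0$ unless $T\subseteq U$. They act only on the variables in $\cR_\sigma$, and $\|\Pi_\tau\|_{L^1\to L^1}\le2^{|T|}$.

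If $H$ visits $\sigma$, then all edges of $H$ that meet $A_\sigma$ lie inside $\Gamma_\sigma$. Hence $\Pi_\tau L^H$ equals $L^H$ if $H$ continues to $\tau$, and is zero otherwise. Thus $\Psi_\tau=\Pi_\tau\Psi_\sigma$.

Let $\Pi^*_\sigma$ be the product of the projections along the path from the root to $\sigma$, so that $\Psi_\sigma=\Pi_\sigma^*L_{[N]}$. The factors commute because they act on disjoint sets of variables. We say that $F$ has \emph{type $\sigma$} if $\Pi_\sigma^*F=F$. A function of type $\sigma$ also has the type of every ancestor of $\sigma$. We need three properties.
\begin{enumerate}
\item[(P1)] $\Pi_\sigma^*$ commutes with multiplication by functions of $Y_{[N]\setminus A_\sigma}$, because it acts only on variables $Y_e$ with $e\cap A_\sigma\ne\emptyset$. It also commutes with every $\E[\,\cdot\mid Y_S]$, and $\|\Pi_\sigma^*\|_{L^1\to L^1}\le2^{|\Gamma_\sigma|-1}$.
\item[(P2)] Suppose that $X_\tau$ has type $\tau$ for each child $\tau$ of $\sigma$, and that $\omega\ge0$ is a function of $Y_{[N]\setminus(A_\sigma\cup i_\sigma)}$. Then $\E[\omega(\sum_\tau X_\tau)^2]=\sum_\tau\E[\omega X_\tau^2]$. This follows by conditioning on the variables outside $\cR_\sigma$.
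\item[(P3)] If $X$ has type $\sigma$, $1\in S$ and $\Gamma_\sigma\not\subseteq S$, then $\E[X\mid Y_S]=0$. Indeed, take $j\in\Gamma_\sigma\setminus S$. At the step that discovered $j$, apply $E_U\Pi_\tau=0$ with $U$ the set of all undiscovered vertices other than $j$. This $E_U$ averages only over variables that involve $j$.
\end{enumerate}

\paragraph{Step 3: The Forward Pass at Size $N$.}
Put $\omega_\sigma=L_{[N]\setminus A_\sigma}$, and for internal $\sigma$ let $\omega_\sigma^+$ be the common value of $\omega_\tau$ over its children. Define the energy $\cE_\sigma(F)=\E[F^2/\omega_\sigma]$, with $0/0=0$. Define functions $F_\sigma$ from the root downwards by
\[
F_{\rm root}=L_{[N]},\qquad F_\tau=\Pi_\tau(I_\sigma F_\sigma),\qquad I_\sigma=\ind\{\omega_\sigma\le\kappa\omega_\sigma^+\}.
\]
By (P1), $F_\sigma$ has type $\sigma$. The root has energy $\E L_{[N]}=1$. By (P2),
\[
\sum_{\tau\text{ child of }\sigma}\cE_\tau(F_\tau)=\E\big[I_\sigma F_\sigma^2/\omega_\sigma^+\big]\le\kappa\,\cE_\sigma(F_\sigma).
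\]
Consequently,
\begin{equation}\label{eq:forward}
\sum_{\tau\text{ leaf}}\kappa^{-|A_\tau|}\cE_\tau(F_\tau)\le1 .
\end{equation}

Next we bound the effect of the truncations. By (P1) and \eqref{eq:hyp},
\[
\|(1-I_\sigma)\Psi_\sigma\|_1=\big\|\Pi_\sigma^*\big((1-I_\sigma)L_{[N]}\big)\big\|_1\le2^{|\Gamma_\sigma|-1}\,\E[(1-I_\sigma)\omega_\sigma]\le2^{|\Gamma_\sigma|}\varepsilon .
\]
Since $F_\tau-\Psi_\tau=\Pi_\tau(I_\sigma F_\sigma-\Psi_\sigma)$, induction on the depth gives
\begin{equation}\label{eq:l1}
\|F_\sigma-\Psi_\sigma\|_1\le|A_\sigma|\,2^{|\Gamma_\sigma|}\varepsilon,\qquad
\|I_\sigma F_\sigma-\Psi_\sigma\|_1\le(|A_\sigma|+1)\,2^{|\Gamma_\sigma|}\varepsilon ,
\end{equation}
the second for internal $\sigma$. At small nodes, both bounds are at most $D2^D\varepsilon$. They are useless at open leaves, which we therefore treat together. For internal $\sigma$,
\[
\sum_{\tau\text{ open child}}(F_\tau-\Psi_\tau)=(I_\sigma F_\sigma-\Psi_\sigma)-\sum_{\tau\text{ small child}}(F_\tau-\Psi_\tau).
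\]
Summing over $\sigma$ and using $2D2^D\le4^D$, we obtain
\begin{equation}\label{eq:decompN}
\Big\|L_{[N]}-\sum_{\tau\text{ closed}}\Psi_\tau-\sum_{\tau\text{ open}}F_\tau\Big\|_1\le4^DM\varepsilon .
\end{equation}

\paragraph{Step 4: Subsampling.}
Fix $1\le m\le n$, and let $S$ be a uniformly random $m$-subset of $[N]$ containing $1$. A node $\sigma$ \emph{survives} if $\Gamma_\sigma\subseteq S$. An open leaf has at least $D$ discovered vertices other than $1$, so it survives with probability at most $(n/N)^D$. By \eqref{eq:forward}, we can fix $S$ such that
\begin{equation}\label{eq:survive}
\sum_{\tau\text{ open, surviving}}\cE_\tau(F_\tau)\le(\kappa n/N)^D .
\end{equation}

From now on we keep only the surviving nodes, which form a subtree. Put $\bar\omega_\sigma=L_{S\setminus A_\sigma}=\E[\omega_\sigma\mid Y_S]$, and define $\bar\omega_\sigma^+$ and $\bar\cE_\sigma$ accordingly. For a leaf $\tau$, set
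\[
X_\tau=\begin{cases}0&\text{if $\tau$ is trivial},\\ w_\tau L_{S\setminus\Gamma_\tau}=\E[\Psi_\tau\mid Y_S]&\text{if $\tau$ is closed and nontrivial},\\ \E[F_\tau\mid Y_S]&\text{if $\tau$ is open}.\end{cases}
\]
By (P1), $X_\tau$ has type $\tau$. Taking $\E[\,\cdot\mid Y_S]$ in \eqref{eq:decompN} and using (P3) gives
\begin{equation}\label{eq:decompS}
\Big\|L_S-L_{S\setminus1}-\sum_{\tau\text{ leaf}}X_\tau\Big\|_1\le4^DM\varepsilon .
\end{equation}

At a nontrivial closed leaf, $\bar\cE_\tau(X_\tau)=\E[w_\tau^2L_{S\setminus\Gamma_\tau}]=\E w_\tau^2$ by independence. At an open leaf, Cauchy--Schwarz gives $X_\tau^2\le\bar\omega_\tau\,\E[F_\tau^2/\omega_\tau\mid Y_S]$, so $\bar\cE_\tau(X_\tau)\le\cE_\tau(F_\tau)$. By \eqref{eq:closed}, \eqref{eq:survive} and symmetry,
\begin{equation}\label{eq:am}
\sum_{\tau\text{ leaf}}\kappa^{|A_\tau|}\bar\cE_\tau(X_\tau)\le a_m:=\sum_{\substack{H\subseteq\binom{[m]}r\text{ connected}\\ m\in V(H),\ |V(H)|\le D}}\kappa^{|V(H)|}\beta(H)+\Big(\frac{\kappa^2n}N\Big)^D .
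\end{equation}
Note that $\sum_{m=1}^na_m=b$. In particular, $a_m\le n$.

\paragraph{Step 5: The Backward Pass at Size $m$.}
Working upwards from the leaves, define for internal $\sigma$
\[
Z_\sigma=\sum_{\tau\text{ child of }\sigma}X_\tau,\qquad X_\sigma=Z_\sigma\,\ind\{\bar\omega_\sigma^+\le\kappa\bar\omega_\sigma\}.
\]
By (P1), $X_\sigma$ has type $\sigma$. By (P2) and the definition of $X_\sigma$,
\[
\E[Z_\sigma^2/\bar\omega_\sigma^+]=\sum_{\tau\text{ child of }\sigma}\bar\cE_\tau(X_\tau),\qquad\bar\cE_\sigma(X_\sigma)\le\kappa\,\E[Z_\sigma^2/\bar\omega_\sigma^+].
\]
Iterating and using \eqref{eq:am} gives $\E[Z_\sigma^2/\bar\omega_\sigma^+]\le a_m$ for every internal $\sigma$. Cauchy--Schwarz and the second bound in \eqref{eq:hyp} now give
\[
\|Z_\sigma-X_\sigma\|_1\le\sqrt{a_m}\;\E\big[\bar\omega_\sigma^+\ind\{\bar\omega_\sigma^+>\kappa\bar\omega_\sigma\}\big]^{1/2}\le\sqrt{2n\varepsilon}.
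\]
The difference $\sum_{\tau\text{ leaf}}X_\tau-Z_{\rm root}$ is the sum of $Z_\sigma-X_\sigma$ over the internal nodes other than the root. Together with \eqref{eq:M} and \eqref{eq:decompS}, this proves
\begin{equation}\label{eq:onestep}
\E\Big[\frac{Z_{\rm root}^2}{L_{S\setminus1}}\Big]\le a_m,\qquad
\|L_S-L_{S\setminus1}-Z_{\rm root}\|_1\le M\big(4^D\varepsilon+\sqrt{2n\varepsilon}\big)\le z:=(16N)^D\sqrt\varepsilon .
\end{equation}

\paragraph{Step 6: Putting It All Together.}
Relabel $S$ as $[m]$, with the root as vertex $m$. Let $f_m=L_{[m]}/L_{[m-1]}=dP_m/dP_m'$, and write $\E'$ for expectation under $P_m'$. By \eqref{eq:onestep},
\[
f_m-1=\phi_m+\zeta_m,\qquad\E'\phi_m^2\le a_m,\qquad\E'|\zeta_m|\le z .
\]
Let $\cD_m=\{f_m>2,\ |\zeta_m|>|\phi_m|\}$. On $\cD_m$ we have $f_m\le2(f_m-1)\le4|\zeta_m|$, so $P_n(\cD_m)\le4z$. Off $\cD_m$, we have $(f_m-1)^2\le4\phi_m^2+2|\zeta_m|$. Put
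\[
u_m=\ind_{\cD_m^c}\log f_m,\qquad s_m=\E'\big[(f_m-1)^2\ind_{\cD_m^c}\,\big|\,Y_{[m-1]}\big].
\]
Then $\sum_m\E_Ps_m\le4b+2nz\le s$.

We use $f\log f\le(f-1)^2+(f-1)$ and $f\log^2f\le(f-1)^2$. Since $f_m$ has conditional mean $1$ under $P_m'$ and exceeds $1$ on $\cD_m$, we also have $\E'[(f_m-1)\ind_{\cD_m^c}\mid Y_{[m-1]}]\le0$. Therefore
\[
\E_P[u_m\mid Y_{[m-1]}]\le s_m,\qquad\E_P[u_m^2\mid Y_{[m-1]}]\le s_m .
\]
Split $u=\sum_{m\le n}u_m$ into its predictable and martingale parts. This gives $\E_P[u_+]\le s+\sqrt s$. Outside an event of $P_n$-probability at most $4nz\le\eta$, we have $u=\log L_{[n]}$. The tail bound follows from Markov's inequality. Finally, by Jensen's inequality,
\[
\TV(P_n,Q_n)=\E_P\big(1-1/L_{[n]}\big)_+\le\eta+\E_P\big[1-\ee^{-u_+}\big]\le\eta+1-\ee^{-s-\sqrt s}.
\]
This proves Theorem~\ref{thm:main}.\qed

\subsection{Two Further Consequences for Graphons}

Here we consider a graphon model that is $(K,\varepsilon)$-inconspicuous at size $N\ge n$, and assume
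\begin{equation}\label{eq:A}\tag{A}
N\ge16,\qquad D\ge2,\qquad\varepsilon\le(p/N)^{4D^2}.
\end{equation}
Then $M\le N^{2D}$, and $\eta\le N^{-2}$ in Theorem~\ref{thm:main}.

\begin{lemma}[Decay of Fourier Weight]\label{lem:decay}
Under \eqref{eq:A}, $B_v(n)\le3\kappa^vn(n/N)^{v-1}$ for $2\le v\le D$.
\end{lemma}
\begin{proof}
Let $\tau$ be a closed leaf with $|\Gamma_\tau|=v$, and put $\tilde F_\tau=\E[F_\tau\mid Y_{\Gamma_\tau}]$. Since $\E[\omega_\tau\mid Y_{\Gamma_\tau}]=1$, Cauchy--Schwarz gives $\E\tilde F_\tau^2\le\cE_\tau(F_\tau)$. By \eqref{eq:closed} and \eqref{eq:l1}, $\|\tilde F_\tau-w_\tau\|_1\le D2^D\varepsilon$. Each value of $Y_{\Gamma_\tau}$ has null probability at least $p^{D^2}$, so $\|\tilde F_\tau-w_\tau\|_2^2\le p^{-D^2}(D2^D\varepsilon)^2$. Summing over these leaves and using \eqref{eq:forward} and \eqref{eq:A},
\[
\sum_\tau\E w_\tau^2\le2\kappa^v+2Mp^{-D^2}(D2^D\varepsilon)^2\le3\kappa^v .
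\]
The left side is the sum of $\beta(H)$ over connected $v$-vertex graphs in $[N]$ that contain vertex $1$. Replacing $[N]$ by $[n]$ multiplies it by $\binom{n-1}{v-1}/\binom{N-1}{v-1}\le(n/N)^{v-1}$. Now sum over the $n$ choices of the root.
\end{proof}

\begin{lemma}[Planted Variance]\label{lem:var}
Assume \eqref{eq:A}. If $H$ is connected, has at most $D$ vertices and has $c$ copies on $[n]$, then $\Var_{P_n}(\SC_H)\le2D\kappa^Dc$.
\end{lemma}
\begin{proof}
Generate the graph from the labels $x_i$ and one independent uniform variable for each pair. Let $\mathcal F_i$ be generated by those of these variables that do not involve vertex $i$. Let $C_i$ be the sum of $\chi_{H'}$ over the copies $H'$ containing $i$, so that $\SC_H-C_i$ is $\mathcal F_i$-measurable. Every nonconstant term in the Hoeffding decomposition of $\SC_H$ involves some vertex. Hence
\[
\Var_P(\SC_H)\le\sum_i\E_P\big(\SC_H-\E_P[\SC_H\mid\mathcal F_i]\big)^2\le n\,\E_PC_1^2 .
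\]

There are $c_1\le\min\{Dc/n,N^D\}$ copies containing vertex $1$. Use the exploration tree on $[n]$, with $\omega_\sigma=L_{[n]\setminus A_\sigma}$. Let $G_\sigma$ be the sum of $\chi_{H'}$ over the copies containing $1$ that visit $\sigma$. It has type $\sigma$, and $G_\sigma^2\le c_1^2p^{-D^2}$. By \eqref{eq:hyp} and (P2),
\[
\E[G_\sigma^2\omega_\sigma]\le\kappa\,\E[G_\sigma^2\omega_\sigma^+]+2\varepsilon c_1^2p^{-D^2}=\kappa\sum_{\tau\text{ child of }\sigma}\E[G_\tau^2\omega_\tau]+2\varepsilon c_1^2p^{-D^2}.
\]
Every copy ends at a closed leaf $\tau$. There $G_\tau$ and $\omega_\tau$ are independent, so $\E[G_\tau^2\omega_\tau]$ is the number of copies reaching $\tau$. Thus
\[
\E_PC_1^2=\E[G_{\rm root}^2\omega_{\rm root}]\le\kappa^D\big(c_1+2M\varepsilon c_1^2p^{-D^2}\big)\le2\kappa^Dc_1.\qedhere
\]
\end{proof}

\section{Preliminaries}\label{sec:prelim}

The applications use three standard facts. Logarithms are natural.

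\begin{fact}[Freedman's Inequality \cite{Fre75}]\label{fact:freedman}
Let $(M_j)$ be a martingale with $M_0=0$, increments bounded by $R$ in absolute value, and total conditional variance at most $V$. Then $\mathbb P(\max_j|M_j|\ge u)\le2\exp\big(-u^2/(2V+2Ru/3)\big)$.
\end{fact}

\begin{fact}\label{fact:turan}
A graph with $v$ vertices, $m$ edges and independence number $\alpha$ satisfies $m\ge3v-6\alpha$ and $m\ge4v-10\alpha$.
\end{fact}
\begin{proof}
By Tur\'an's theorem, $m$ is at least the number of edges in some disjoint union of $\alpha$ cliques on $v$ vertices. For every integer $k$, we have $\binom k2\ge3k-6$ and $\binom k2\ge4k-10$.
\end{proof}

\begin{fact}[Spherical Harmonics]\label{fact:harmonics}
Let $d\ge3$, and let $\varphi_j$ denote the projection of $\varphi\in L^2(\mathbb S^{d-1})$ onto the spherical harmonics of degree $j$.
\begin{enumerate}
\item This space has dimension $N_j=\binom{d+j-2}{j}+\binom{d+j-3}{j-1}$, which increases in $j$ and is at least $(d/2j)^j$ for $j\ge1$ \cite{DX13}.
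\item A bounded kernel $\psi(\langle x,y\rangle)$ acts on it as a scalar $\theta_j$, and $\|\psi(\langle x,\cdot\rangle)_j\|_2=|\theta_j|\sqrt{N_j}$ for all $x$ (Funk--Hecke formula \cite{DX13}).
\item $\|\varphi_j\|_q\le(q-1)^{j/2}\|\varphi_j\|_2$ for $q\ge2$ (see \cite{Duo87}, or \cite[Section 3]{DMSWX26b} for a short proof).
\end{enumerate}
\end{fact}

\section{Optimality of Signed Subgraph Counts}\label{sec:counts}

\begin{proof}[Proof of Theorem~\ref{thm:nogap}]
Let $N=\lceil n^{1+\gamma}\rceil$. Both $D\ge2$ and $\kappa$ are constant, and \eqref{eq:A} holds for large $n$. Since $\gamma D>1$, the quantities in Theorem~\ref{thm:main} satisfy $b\le\kappa^DB+o(1)$ and $\eta=o(1)$. Hence $B\to0$ implies $\TV\to0$. Likewise, along any subsequence on which $B$ is bounded, $\TV$ stays bounded away from $1$.

For the other directions, note that there are at most $2^{D^2}$ isomorphism types of connected graphs on at most $D$ vertices. So one of them, say $H$ with $c$ copies on $[n]$, has $c\,\Phi(H)^2\ge2^{-D^2}B$. The means of $\SC_H$ under $P_n$ and $Q_n$ differ by $\Delta=c\,|\Phi(H)|$. Its null variance is $c$, so by Lemma~\ref{lem:var} the sum $V$ of its two variances is at most $3D\kappa^Dc$. Thus
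\begin{equation}\label{eq:snr}
\Delta^2/V\ge B/C,\qquad C:=3D\kappa^D2^{D^2}.
\end{equation}
Let $y$ be the midpoint of the two means. By Chebyshev's inequality, comparing $\SC_H$ with $y$ has total error at most $4C/B$. This completes part 2. By Cauchy--Schwarz,
\[
\Delta^2=\Big(\int(\SC_H-y)\,d(P_n-Q_n)\Big)^2\le2\,\TV\int(\SC_H-y)^2\,d(P_n+Q_n)=\TV\cdot(2V+\Delta^2).
\]
With \eqref{eq:snr}, this gives $\TV\ge B/(B+2C)$, which completes part 1.

For part 3, the signed count already has total error at most $\xi$ if $B\ge4C/\xi$. Suppose that $B<4C/\xi$. For large $n$ we have $B_v(2n)\le4^vB_v(n)$ for $v\le D$. So Theorem~\ref{thm:main}, applied at size $2n$, gives a constant $t$ with $P_{2n}(L_{[2n]}>\ee^t)\le\xi/2$. Put
\[
F=L_{[2n]}\ind\{L_{[2n]}\le\ee^t\},\qquad\bar F=\E_Q[F\mid Y_{[n]}].
\]
Then $\|\bar F-L_{[n]}\|_1\le\xi/2$ and $\|F\|_2^2\le\ee^t$. The function $F$ is invariant under relabelling vertices, and at most a $2^{-v}$ fraction of the copies of a $v$-vertex graph in $[2n]$ lie in $[n]$. Hence the Fourier weight of $\bar F$ on graphs with more than $j$ vertices is at most $2^{-j}\ee^t$. Choose a constant $j$ that makes this at most $\xi^2/4$, and let $g$ be the part of $\bar F$ on graphs with at most $j$ vertices. Then $\|g-L_{[n]}\|_1\le\xi$.

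Wherever the events $\{g>1\}$ and $\{L_{[n]}>1\}$ disagree, $|L_{[n]}-1|\le|L_{[n]}-g|$. So the advantage of $\{g>1\}$ is at least $\TV-\xi$, and we take $g_n=g-1$.
\end{proof}

\section{Distinguishing Concentrated Graphons and \ER}\label{sec:conc}

\subsection{Concentration Makes Vertices Inconspicuous}

The following martingale argument adapts the analysis of intersections of random caps and anti-caps in \cite{LMSY22}.

\begin{proof}[Proof of Proposition~\ref{prop:incon}]
Let $a_j=Y_{jN}$ for $j<N$. Given $x_1,\dots,x_{N-1}$, the rest of the graph is independent of $(a_j)$ and has the same law whether vertex $N$ is genuine or an impostor. It therefore suffices to compare the two laws of $(x_j,a_j)_{j<N}$. Call the genuine law $\mathbb P_1$ and the impostor law $\mathbb P_0$. The likelihood ratio of the first $j$ pairs is
\[
g_j=\int\prod_{i\le j}\ell(a_i;x_i,z)\,\mu(dz).
\]
Let $\nu_j$ have density $g_j^{-1}\prod_{i\le j}\ell(a_i;x_i,z)$ with respect to $\mu$. A direct computation gives
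\[
g_j-g_{j-1}=g_{j-1}\,\phi_j\,\frac{a_j-p}{1-p},\qquad\phi_j=\frac1p\int W(x_j,z)\,\nu_{j-1}(dz)-1 .
\]

Set $h=4Np\log(\ee/p)$ and $\delta=1/(10\sqrt{Npt})$. The assumptions give $h\ge t$ and $\sqrt{ht/d}\le\delta\le1/(10t)$. Let $J$ be the first $j<N$ at which
\[
\text{(i) }|\phi_j|>\delta,\qquad\text{(ii) }a_1+\dots+a_j>4Np,\qquad\text{or}\qquad\text{(iii) }g_j\notin[1/2,2],
\]
with $J=\infty$ if there is none. We bound each cause under $\mathbb P_0$.

For $j\le J$, the density of $\nu_{j-1}$ is at most $2p^{-4Np}(1-p)^{-N}\le\ee^h$. By Definition~\ref{def:conc}, the process stops because of (i) with probability at most $(N-1)\ee^{-t}$. By a Chernoff bound, (ii) has probability at most $\ee^{-Np}\le\ee^{-t}$. For (iii), consider the martingale with increments $(g_j-g_{j-1})\ind\{j\le J,\ |\phi_j|\le\delta\}$. Its increments are at most $2\delta\le1/(5t)$ in absolute value, and its total conditional variance is at most $8\delta^2Np=0.08/t$. If the process stops because of (iii) and not (i), this martingale reaches $1/2$ in absolute value. By Fact~\ref{fact:freedman}, this has probability at most $2\ee^{-t}$.

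Thus $\mathbb P_0(J<\infty)\le3N\ee^{-t}$. One step multiplies $g_j$ by at most $1/p\le N$, so $g_J\le2N$ and
\[
\mathbb P_1(J<\infty)=\E_{\mathbb P_0}[g_J\ind\{J<\infty\}]\le6N^2\ee^{-t}.
\]
On $\{J=\infty\}$, the likelihood ratio lies in $[1/2,2]$. The claim follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:universal}}

Write $\Lambda=\log n$ and let $n$ be large. Decreasing $d$ weakens Definition~\ref{def:conc}, so we may assume $d=(np)^3\Lambda^{22}$. Set
\[
D=\lceil\Lambda\rceil,\qquad t=\Lambda^4,\qquad N=\big\lceil n\sqrt{np}\,\Lambda^4\big\rceil,\qquad\delta=t/\sqrt d=(np)^{-3/2}\Lambda^{-7}.
\]
Then $N\le n^2$, $Np\ge t$ and $(Npt)^2\log(\ee/p)=O((np)^3\Lambda^{17})$. Proposition~\ref{prop:incon} shows that the model is $(2,\varepsilon)$-inconspicuous at size $N$ with $\varepsilon=6N^2\ee^{-\Lambda^4}$, and \eqref{eq:A} holds. We have $\kappa=4$ and $n(16n/N)^D\to0$. By Theorem~\ref{thm:main}, it remains to prove
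\begin{equation}\label{eq:goal}
\sum_{v=2}^D4^vB_v(n)\to0 .
\end{equation}
By regularity, $\Phi(H)=0$ if $H$ has a vertex of degree one. For the other graphs, the following crude estimate is enough.

\begin{lemma}\label{lem:crude}
Suppose that $H$ has $v\le D$ vertices, $m$ edges, minimum degree at least two and independence number $\alpha$. Then $\beta(H)\le(400p)^m\delta^{2\alpha}$.
\end{lemma}
\begin{proof}
Put $R_{ij}=W(x_i,x_j)/p$. For $J\subseteq V(H)$, let $c(J)=\int\prod_{j\in J}(W(z,x_j)/p)\,\mu(dz)$. Call the labels \emph{good} if $(1-\delta)^{|J|}\le c(J)\le(1+\delta)^{|J|}$ for all $J$. Since $D\delta=o(1)$, these bounds imply $|c(J)-1|\le2|J|\delta\le1/2$.

Suppose that the bounds hold for $J\setminus j$, where $j=\max J$. The probability measure with density proportional to $\prod_{i\in J\setminus j}W(z,x_i)$ is then at most $2p^{-D}\mu\le\ee^t\mu$. By Definition~\ref{def:conc} with $h=t$, the bounds fail for $J$ with probability at most $\ee^{-t}$ over $x_j$. So the labels are good except with probability $2^D\ee^{-t}$. All integrands below are bounded by $p^{-D^2}$, so bad labels contribute at most $2^D\ee^{-t}p^{-D^2}\le\delta^D$ to each expectation.

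For $H'\subseteq H$, let $\mathsf t(H')=\E\prod_{ij\in H'}R_{ij}$. Integrating out a vertex $i$ with neighbourhood $J$ produces the factor $c(J)$. Hence $\mathsf t(H')\le2\,\mathsf t(H'-i)+1$, and by induction $\mathsf t(H')\le3^v$.

Now let $I$ be an independent set of size $\alpha$. In $\E\prod_{ij\in H}(R_{ij}-1)$, integrating out a vertex $i\in I$ of degree $k$ produces the factor $\sum_J(-1)^{k-|J|}(c(J)-1)$, summed over the subsets $J$ of its neighbourhood. For good labels, this is at most $2^k\cdot2k\delta\le4^k\delta$ in absolute value. On the $m'$ edges not meeting $I$, we use $|R_{ij}-1|\le R_{ij}+1$ and expand the product. Since $v\le m$,
\[
\Big|\E\prod_{ij\in H}(R_{ij}-1)\Big|\le4^{m-m'}\delta^\alpha\cdot2^{m'}3^v+\delta^D\le13^m\delta^\alpha .
\]
Finally, $\beta(H)$ equals $(p/(1-p))^m$ times the square of this expectation.
\end{proof}

\paragraph{Case 1) $p\ge n^{-1/3}$.}
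Only triangles contribute for $v\le3$, and Lemma~\ref{lem:crude} gives $B_3(n)=O((np)^3\delta^2)=O(\Lambda^{-14})$. In this case $n/N\le n^{-1/3}\Lambda^{-4}$. By Lemma~\ref{lem:decay},
\[
\sum_{v=4}^D4^vB_v(n)\le3n\sum_{v\ge4}16^v(n/N)^{v-1}=O\big(n(n/N)^3\big)=O(\Lambda^{-12}).
\]

\paragraph{Case 2) $p<n^{-1/3}$.}
Consider the graphs of minimum degree at least two with given parameters $(v,m,\alpha)$. Put
\[
j=\max\{v-3\alpha,0\},\qquad k=m-v-2j .
\]
We claim that $k\ge0$ and $m\le4k+6\alpha$. If $j=0$, then $k=m-v\ge0$ and $m\le k+3\alpha$. If $j>0$, then $k=m-3v+6\alpha$, and Fact~\ref{fact:turan} gives $k\ge0$ and $k\ge j-\alpha$. Hence $m=k+3\alpha+3j\le4k+6\alpha$.

There are at most $n^vD^{2m}$ such graphs on $[n]$. Let $C=1600D^2$. By Lemma~\ref{lem:crude}, their contribution to \eqref{eq:goal} is at most
\[
C^mn^vp^m\delta^{2\alpha}=C^m(np)^{v-3\alpha}p^{m-v}\Lambda^{-14\alpha}\le C^m(np^3)^jp^k\Lambda^{-14\alpha}\le(C^4p)^k(C^6\Lambda^{-14})^\alpha .
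\]
Here we used $np\ge1$ and $np^3\le1$. We have $C^4p=o(1)$ and $C^6\Lambda^{-14}=O(\Lambda^{-2})$. The triple $(v,k,\alpha)$ determines $m$. Summing over $v\le D$, $k\ge0$ and $\alpha\ge1$ gives $O(D\Lambda^{-2})=o(1)$.

This proves \eqref{eq:goal} and Theorem~\ref{thm:universal}.\qed

\section{Arbitrary Kernels on the Sphere}\label{sec:sphere}

\begin{proof}[Proof of Proposition~\ref{prop:sphere}]
Regularity follows from rotation invariance. Put $\lambda=\log(\ee/p)\ge1$. Take $h\ge t\ge1$ with $\delta^2:=10^6\lambda^2ht/d\le1$; in particular $d\ge3$.

We first bound the harmonic components of a probability density $\varphi\le\ee^a$, where $a\ge1$. By H\"older's inequality and Fact~\ref{fact:harmonics}, for $q\ge2$,
\[
\|\varphi_j\|_2^2=\langle\varphi,\varphi_j\rangle\le\|\varphi\|_{q/(q-1)}\|\varphi_j\|_q\le\ee^{a/q}(q-1)^{j/2}\|\varphi_j\|_2 .
\]
The choices $q=a+1$ and $q=2+a/j$ give the usual level-$j$ inequalities
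\begin{equation}\label{eq:level}
\|\varphi_j\|_2\le\ee\,a^{j/2},\qquad\|\varphi_j\|_2\le\ee^j(1+a/j)^{j/2}.
\end{equation}

Let $\theta_j$ be the eigenvalues of the kernel $W/p$. Each $W(x,\cdot)/p$ is a probability density bounded by $\ee^\lambda$, so its squared $L^2$ norm is also at most $\ee^\lambda$. By Fact~\ref{fact:harmonics} and \eqref{eq:level},
\begin{equation}\label{eq:eig}
|\theta_j|\le\ee\,(2\lambda j/d)^{j/2},\qquad\theta_j^2\le\ee^\lambda/N_j .
\end{equation}
Now let $\varphi=d\nu/d\mu\le\ee^h$. The function in Definition~\ref{def:conc} is $\sum_{j\ge1}\theta_j\varphi_j$. We split this sum at $J=\lceil8h\lambda\rceil\le9h\lambda$.

For $j\le J$, Fact~\ref{fact:harmonics}, \eqref{eq:level} and \eqref{eq:eig} give
\[
\|\theta_j\varphi_j\|_{t+1}\le\ee\Big(\frac{2\ee^2t\lambda(j+h)}d\Big)^{j/2}\le\ee\Big(\frac{20\ee^2\delta^2}{10^6}\Big)^{j/2}\le\ee\Big(\frac\delta{50}\Big)^j .
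\]
The sum of these norms is at most $\ee\delta/49$. By Markov's inequality, the low-degree part exceeds $\delta/2$ in absolute value with probability at most $(2\ee/49)^{t+1}\le\ee^{-t}/2$.

For $j>J$, we use $\|\varphi\|_2^2\le\ee^h$, $N_j\ge(d/2J)^J$ and $2J/d\le\delta^2/\ee$. This gives
\[
\Big\|\sum_{j>J}\theta_j\varphi_j\Big\|_2^2\le\ee^{\lambda+h}(2J/d)^J\le\delta^2\ee^{\lambda+h-8h\lambda}\le\delta^2\ee^{-6t}.
\]
So the high-degree part exceeds $\delta/2$ in absolute value with probability at most $4\ee^{-6t}\le\ee^{-t}/2$.
\end{proof}

Corollary~\ref{cor:sphere} follows from Proposition~\ref{prop:sphere} and Theorem~\ref{thm:universal}, since $10^6\log^2(\ee/p)\le\log^3n$ for $p\ge1/n$ and large $n$.

\section{Discussion}

We showed that in any latent space model whose vertices are individually inconspicuous, small connected subgraphs control the total variation distance to the null. An information-theoretic lower bound then splits into a Fourier computation and a problem with one hidden label. The second problem only has to be solved up to a constant factor in the likelihood ratio.

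Our failure probability $\varepsilon$ must be $N^{-\Omega(D)}$, because every small node of the exploration tree contributes an error. We do not know whether part 3 of Theorem~\ref{thm:nogap} survives under the weaker assumption $\varepsilon=o(1/N)$, which corresponds to a typical sample having no conspicuous vertex.

A second question concerns models far from the null. Theorem~\ref{thm:nogap} approximates the likelihood ratio when the low-degree weight is bounded. An efficient approximation of the log-likelihood under Definition~\ref{def:incon} alone would give optimal efficient tests between two different latent space models.

Finally, we have not optimized the logarithmic factors in Theorem~\ref{thm:universal} and Corollary~\ref{cor:sphere}. Our argument does not give the conjectured factor $\log^3(1/p)$ for the threshold kernel.

\end{document}
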